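\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\brank}{\underline{\operatorname{rank}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gap}{Gap}
\newcommand{\T}{\mathsf{T}}

\title{Randomized Real Verifiers Are No Stronger Than Linear Sketches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given real matrices $A,B,C$, we ask how far $C$ is from $AB$. We prove that when the residual $C-AB$ is small, the answer of any real arithmetic algorithm of cost $s$ is determined by a linear sketch of the residual, whose directions may depend on the measured values. The part of the product that the sketch measures has border rank $O(s)$. Gaussian lower bounds for sketches thus become time lower bounds for arbitrary randomized algorithms with two-sided error. We obtain two tight results. For $n\times n$ matrices and $2\le p\le\infty$, estimating the entrywise $\ell_p$ error within a factor $n^{\kappa+o(1)}$ has the same exponent as reading the input and computing an $n^\gamma\times n\times n^\gamma$ product, where $\gamma=\max(0,1-2/p-\kappa)$. In particular, estimating the largest error is as hard as matrix multiplication. For a fixed generic matrix $M$ and unlimited preprocessing, estimating $\|y-Mx\|_2$ within a factor $1+\delta$ takes $\Theta(n\min(n,\delta^{-2}))$ steps. Both results are unconditional.
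\end{abstract}

\section{Introduction}

A product computed with rounding is rarely exact, so a verifier has to judge the size of the residual $E=C-AB$. Freivalds' method \cite{Freivalds} does this for one norm. If $r$ is a vector of random signs, then $Er=Cr-A(Br)$ costs $O(n^2)$ steps, and its expected squared length is the sum of the squared entries of $E$. That length says little about the largest entry.

For example, consider the residuals
\[
E_1=\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad
E_2=\begin{pmatrix}2&0\\0&0\end{pmatrix}.
\]
For every sign vector $r$, both $E_1r$ and $E_2r$ have length $2$, although the largest entries differ by a factor of $2$. At size $n$, a matrix of signs has the same sum of squares as a matrix with a single entry $n$. It is known that many linear measurements are needed to notice one large entry among many small ones \cite{ANPW}. This is not yet a bound on running time. The verifier holds every entry of $A,B,C$, and it may combine them in tests of exponential degree.

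Can such tests do better than linear measurements? Chen \cite{Chen} showed that a deterministic test of $E=0$ costs as much as multiplication, by recovering $AB$ from the equalities on an accepting path. A randomized verifier with a tolerance supplies no such equalities. We will use the functions whose signs it tests.

Move $A$ and $B$ in directions $U$ and $V$, and correct $C$ to first order only. The residual becomes
\[
(C+\alpha\,UB+\beta\,AV)-(A+\alpha U)(B+\beta V)=E-\alpha\beta\,UV .
\]
Suppose a small circuit in $A,B,C$ computes a function $G(E)$ of the residual alone. Its gradient with respect to $C$ then has a small circuit too. After the substitution above, the coefficient of $\alpha\beta$ in that gradient is $-H(UV)$, where $H$ is the Hessian of $G$ at $E$. So the circuit yields as many independent linear measurements of the product $UV$ as the rank of $H$. A general test also depends on $A,B$ directly. This dependence drops out in the limit $E=\eps\xi$, $\eps\to0$, and the limit is the source of border rank.

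We must then show that the tests see nothing beyond these measurements. The polynomial
\[
\xi_2+\xi_1\xi_3+\xi_1^2\xi_4+\dots+\xi_1^{m-2}\xi_m
\]
involves every coordinate, yet two linear measurements determine it. The first is $\xi_1$, and the second is chosen after $\xi_1$ is known. For an arbitrary path we will find one combination $G$ of the tests such that every test is constant along the kernel of the Hessian of $G$. This divides the residuals into affine subspaces on which the answer does not change.

A division into affine subspaces is not enough for a lower bound on randomized algorithms. The lines through the origin also divide the space, and a Gaussian vector conditioned on its line is far from Gaussian on that line. Our subspaces cannot converge in this way. Sliding along them has a Jacobian determinant that is a polynomial with a polynomial reciprocal, hence equal to $1$. A Gaussian residual therefore remains exactly Gaussian in every unmeasured direction, and this is the property that the lower bounds for sketches use.

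\section{Model and notation}

\paragraph{Decision trees.} We use the model of \cite{Chen}. A tree is finite, has real inputs, and may use any real constants. A step is an addition, subtraction, multiplication, division, comparison, or sign test, and its operands are inputs, constants, or earlier results. No input may lead to a division by zero. Each leaf accepts or rejects. The cost is the largest number of steps taken on any input. A \emph{randomized tree} of cost $s$ is a Borel probability distribution on trees of cost at most $s$, where a tree is specified by one of countably many shapes and a list of constants. Random choices and precomputation are thus free. A randomized tree solves a problem if it is right with probability at least $2/3$ on every input that satisfies the promise.

\paragraph{Approximate verification.} Let $g:\R^d\to\R^m$ be a polynomial map, let $2\le p\le\infty$, and let $K>1$. The problem $\Gap_p(g,K)$ has input $(x,y,\tau)$ with $\tau>0$. The tree must accept if $\|y-g(x)\|_p\le\tau$ and reject if $\|y-g(x)\|_p\ge K\tau$. Norms of matrices are always entrywise.

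\paragraph{Border rank.} A bilinear map has rank at most $R$ if all its components are linear combinations of $R$ products of a linear form in the first argument and a linear form in the second. It has border rank $\brank\le R$ if it is a limit of such maps. Allowing complex coefficients can only lower these numbers. We write $\langle a,b,c\rangle$ for the product of an $a\times b$ matrix and a $b\times c$ matrix. For $0\le\gamma\le1$, let $\omega(\gamma)$ be the infimum of the numbers $t$ for which $\langle\lceil n^\gamma\rceil,n,\lceil n^\gamma\rceil\rangle$ has complex rank $O(n^t)$. Then $\omega=\omega(1)$ is the exponent of matrix multiplication.

\paragraph{Sketches.} A \emph{sketch} on $\R^m$ is a smooth map $P$, from an open set $W\subseteq\R^m$ of full measure to the orthogonal projections of $\R^m$, with two properties.
\begin{itemize}
\item[(S1)] For each $\xi\in W$, the affine subspace $\xi+\ker P(\xi)$ lies in $W$, and $P$ is constant on it.
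\item[(S2)] If $\xi$ is a standard Gaussian vector and $\Sigma=P(\xi)\xi$, then conditionally on $\Sigma$ the vector $\xi-\Sigma$ is standard Gaussian on $\ker P(\xi)$.
\end{itemize}
The subspaces in (S1) are the \emph{fibers} of the sketch. The point $\Sigma$ lies on the fiber of $\xi$, so it determines both that fiber and $P(\xi)$. The \emph{size} of the sketch is the largest rank of $P(\xi)$. A constant projection gives an ordinary linear sketch. In general the measured directions may depend on the measured values, and we do not require that they be chosen one after another.

\section{Main results}

\begin{theorem}[Main theorem]\label{thm:main}
Let $g:\R^d\to\R^m$ be a polynomial map, and consider any tree of cost $s$ with inputs $(x,y,\eps)\in\R^d\times\R^m\times\R$. For every $x_0$ outside a proper algebraic subset of $\R^d$ there is a sketch $P$ on $\R^m$ with the following property. For $\xi\in W$ and all sufficiently small $\eps>0$, the input $(x_0,\,g(x_0)+\eps\xi,\,\eps)$ follows a path that depends only on the fiber of $\xi$. Moreover:
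\begin{itemize}
\item[(a)] If $g$ is a bilinear map $T$, then $\brank\bigl(P(\xi)\circ T\bigr)\le30s$ for every $\xi\in W$.
\item[(b)] If $g(x)=Mx$ and the entries of $M$ are algebraically independent over $\Q$, then the sketch has size at most $(4s+d+m+1)/d$.
\end{itemize}
\end{theorem}

The theorem makes no assumption about what the tree decides. It therefore applies to each tree in the support of a randomized algorithm.

\begin{corollary}\label{cor:mm}
Fix $2\le p\le\infty$ and $\kappa\ge0$, and put
\[
\gamma=\max(0,\,1-2/p-\kappa),\qquad \eta=\max(2,\omega(\gamma)).
\]
Let $K=n^{\kappa+o(1)}$ with $K>1$. Every randomized tree for $\Gap_p(\langle n,n,n\rangle,K)$ has cost at least $n^{\eta-o(1)}$. If also $K\ge\ln^2n$, there is one of cost $n^{\eta+o(1)}$. For $p=\infty$ and constant $K$, the lower bound is $\Omega(n^\omega/\log^2n)$.
\end{corollary}

\begin{corollary}\label{cor:mv}
Let $M$ be an $n\times n$ matrix whose entries are algebraically independent over $\Q$, regarded as a fixed linear map.
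\begin{itemize}
\item[(i)] For $0<\delta\le1$, the least cost of a randomized tree for $\Gap_2(M,1+\delta)$ is $\Theta(n\min(n,\delta^{-2}))$.
\item[(ii)] For $2\le p\le\infty$ and $K>1$, every randomized tree for $\Gap_p(M,K)$ has cost
\[
\Omega\bigl(n+n^{2-2/p}/(K^2\log n)\bigr).
\]
If $K\ge\ln^2n$, there is one of cost $O(n\log n+n^{2-2/p}\log^3n/K^2)$.
\end{itemize}
\end{corollary}

Almost every real matrix satisfies the hypothesis of Corollary~\ref{cor:mv}. Its upper bounds hold for all matrices.

\section{Proof of the main theorem}

We first replace each test by its leading term as $\eps\to0$. For the leading terms on one path we construct affine fibers and a family of volume-preserving maps along them. These give the sketch. The last two subsections bound what it measures, first by counting multiplications and then by counting constants.

\subsection{Leading terms of the tests}

Along a path, represent each value as a quotient of two polynomials in $(x,y,\eps)$, using the usual rules for fractions without cancellation. The denominators are nonzero at every input that reaches the step in question. The sign of a value is then the sign of its numerator times its denominator, and a comparison is the sign test of a difference. Thus each test of the tree has a polynomial $f$, and an input follows a path exactly when the polynomials on that path have the prescribed signs.

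An addition or subtraction of fractions takes three multiplications, a product or quotient two, a sign test one, and a comparison four. On a path taken by some input, the test polynomials $f_1,\dots,f_r$ and their squares are therefore computed by a circuit with no divisions and at most $5s$ multiplications. Here and below, linear combinations are not counted as multiplications.

For each nonzero test polynomial $f$, write
\[
f\bigl(x,\,g(x)+\eps\xi,\,\eps\bigr)=\eps^{\nu}\,\hat f(x,\xi,\eps),
\]
where $\hat f$ is a polynomial and $\hat f(x,\xi,0)$ is not identically zero. The left-hand side is nonzero because the substitution is invertible for $\eps\ne0$. For $f=0$ put $\nu=0$ and $\hat f=0$. Call $x_0$ \emph{admissible} if the polynomial
\[
h(\xi)=\hat f(x_0,\xi,0)
\]
is nonzero for every nonzero test polynomial $f$ of the tree. The other points form a proper algebraic subset of $\R^d$. Fix an admissible $x_0$.

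Outside a null set of $\xi$, none of these nonzero polynomials $h$ vanishes. For such a $\xi$ and small $\eps>0$, every test polynomial at the input $(x_0,g(x_0)+\eps\xi,\eps)$ has the sign of its $h(\xi)$. The input therefore follows a definite path, which we call the \emph{limiting path} of $\xi$. For a path $\pi$ with leading terms $h_1,\dots,h_r$ that occurs in this way, let $\Omega_\pi$ be the set where $h_1,\dots,h_r$ have the signs prescribed by $\pi$. These sets are open and disjoint, their union has full measure, and every point of $\Omega_\pi$ has limiting path $\pi$.

\subsection{Affine fibers of the gradient}

\begin{lemma}\label{lem:fibers}
Let $h_1,\dots,h_r$ be real polynomials on $\R^m$. There are real numbers $\lambda_j,\mu_j$ for which the polynomial $G=\sum_j(\lambda_jh_j+\mu_jh_j^2)$ has the following properties. Let $H$ be its Hessian, let $W_G$ be the open set of full measure on which $H$ has maximal rank, and let $\Pi(\xi)$ be the orthogonal projection onto $N(\xi)=\ker H(\xi)$.
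\begin{itemize}
\item[(i)] For $\xi\in W_G$, the subspace $\xi+N(\xi)$ lies in $W_G$, and $N,h_1,\dots,h_r$ are constant on it.
\item[(ii)] For every $w\in\R^m$, the map $\xi\mapsto\xi+\Pi(\xi)w$ is a volume-preserving diffeomorphism of $W_G$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose the coefficients so that the maximal rank $k$ of $H$ is as large as possible. Take $\xi\in W_G$ and a nonzero $z\in N(\xi)$. Let $S$ be the Hessian at $\xi$ of some $h_j$ or $h_j^2$. By the choice of the coefficients, $H(\xi)+tS$ has rank at most $k$ for every real $t$. Restrict this quadratic form to $N(\xi)^\perp\oplus\R z$, which has dimension $k+1$. Its determinant there vanishes identically in $t$. The coefficient of $t$ is $z^\T Sz$ times the nonzero determinant of $H(\xi)$ on $N(\xi)^\perp$. Hence $z^\T Sz=0$. Since
\[
z^\T\nabla^2(h_j^2)\,z=2h_j\,z^\T\nabla^2h_j\,z+2(\nabla h_j\cdot z)^2,
\]
the derivative of every $h_j$ vanishes along $N(\xi)$.

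The map $\nabla G$ has constant rank on $W_G$. In a suitable neighborhood of $\xi$, its image is a manifold and its fibers are connected manifolds with tangent spaces $N$. At $\nabla G(\xi')$ the tangent space of the image is $\operatorname{im}H(\xi')=N(\xi')^\perp$, because $H$ is symmetric. So $N$ is constant on the local fiber through $\xi$, which is therefore an open piece of $\xi+N(\xi)$. The polynomials $\nabla G$ and $h_j$ are constant on this piece, and hence on all of $\xi+N(\xi)$.

Now fix $w$ and put $z(\xi)=\Pi(\xi)w$, a smooth vector field on $W_G$. We have shown that $\nabla G(\xi+tz(\xi))=\nabla G(\xi)$ for all $\xi\in W_G$ and $t\in\R$. Differentiating in $\xi$ gives
\begin{equation}\label{eq:transport}
H\bigl(\xi+tz(\xi)\bigr)\,\bigl(I+t\,Dz(\xi)\bigr)=H(\xi).
\end{equation}
The first factor thus has rank at least $k$. It annihilates $N(\xi)$, since $\nabla G$ is constant on $\xi+N(\xi)$. So $\xi+tz(\xi)$ lies in $W_G$, and the kernel of $H$ there is $N(\xi)$. As $w$ is arbitrary, this proves (i).

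By (i), the matrix $Dz(\xi)$ also annihilates $N(\xi)$. With respect to $N(\xi)^\perp\oplus N(\xi)$, equation \eqref{eq:transport} reads
\[
\begin{pmatrix}H_t&0\\0&0\end{pmatrix}
\begin{pmatrix}I+tZ&0\\ tZ'&I\end{pmatrix}
=\begin{pmatrix}H_0&0\\0&0\end{pmatrix}.
\]
Hence $\det H_t\cdot\det(I+tZ)=\det H_0\ne0$. Both factors are polynomials in $t$, so both are constant, and $\det(I+t\,Dz)=\det(I+tZ)=1$. Finally, (i) shows that $\xi\mapsto\xi-z(\xi)$ is inverse to $\xi\mapsto\xi+z(\xi)$ on $W_G$. This proves (ii).
\end{proof}

\subsection{The Gaussian law on a fiber}

Apply the lemma to the leading terms on each limiting path $\pi$. Let $W$ be the union of the sets $\Omega_\pi\cap W_G$, and on each of them put $P=I-\Pi$. Because the $h_j$ are constant on $\xi+N(\xi)$, this subspace stays inside the set $\Omega_\pi\cap W_G$ that contains $\xi$. So (S1) holds and the limiting path is constant on fibers. Moreover, each map $\xi\mapsto\xi-\Pi(\xi)w$ is a volume-preserving bijection of $W$ that leaves $\Sigma=P(\xi)\xi$ unchanged.

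Let $\varphi$ be the standard Gaussian density and let $\psi\ge0$ be a Borel function. Changing variables by this bijection gives
\[
\int\psi(\Sigma)\,\varphi(\xi)\,d\xi
=\int\psi(\Sigma)\,\varphi(\xi-\Pi w)\,d\xi
=\int\psi(\Sigma)\,e^{\langle\Pi\xi,w\rangle-\|\Pi w\|_2^2/2}\,\varphi(\xi)\,d\xi .
\]
The projection $\Pi$ is a function of $\Sigma$. Consequently
\begin{equation}\label{eq:mgf}
\E\bigl[e^{\langle\xi-\Sigma,w\rangle}\bigm|\Sigma\bigr]=e^{\|\Pi w\|_2^2/2}.
\end{equation}
Almost surely this holds for all rational $w$ at once. A moment generating function that is finite on a dense set is finite and continuous everywhere, so it holds for all $w$. The right-hand side is the moment generating function of the standard Gaussian on $\ker P$. This proves (S2).

\subsection{Counting multiplications}

Fix $\xi_0\in W$, with its limiting path and the coefficients $\lambda_j,\mu_j$ chosen for that path, and write $H=H(\xi_0)$. Define
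\[
\hat G(x,\xi,\eps)=\sum_j\bigl(\lambda_j\hat f_j+\mu_j\hat f_j^2\bigr),\qquad
F_\eps(x,y)=\sum_j\bigl(\lambda_j\eps^{-\nu_j}f_j+\mu_j\eps^{-2\nu_j}f_j^2\bigr)(x,y,\eps).
\]
Then $\hat G$ is a polynomial with $\hat G(x_0,\xi,0)=G(\xi)$. For each fixed $\eps>0$,
\begin{equation}\label{eq:grad}
\nabla_yF_\eps(x,y)=\eps^{-1}\,(\nabla_\xi\hat G)\Bigl(x,\ \frac{y-g(x)}{\eps},\ \eps\Bigr).
\end{equation}
The polynomial $F_\eps$ needs at most $5s$ multiplications. By the theorem of Baur and Strassen \cite{BS}, a polynomial and all its first derivatives can be computed with three times as many multiplications as the polynomial alone. So $\nabla_yF_\eps$ needs at most $15s$.

For (a), write $x_0=(u,v)$ and substitute
\[
x=(u+\alpha U,\ v+\beta V),\qquad
y=T(u,v)+\eps\xi_0+\alpha\,T(U,v)+\beta\,T(u,V),
\]
where $\alpha^2=\beta^2=0$. Let $B_\eps(U,V)$ be the coefficient of $\alpha\beta$ in $\nabla_yF_\eps$. At every gate the coefficient of $\alpha$ is a linear form in $U$ and the coefficient of $\beta$ is a linear form in $V$. The inputs have no $\alpha\beta$ term. The $\alpha\beta$ coefficient of a product is a linear combination of the $\alpha\beta$ coefficients of its factors and two new products of such forms. Therefore $\rank B_\eps\le30s$.

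Under the same substitution $(y-T(x))/\eps=\xi_0-\alpha\beta\,T(U,V)/\eps$. By \eqref{eq:grad},
\[
-\eps^2B_\eps(U,V)=\nabla_\xi^2\hat G(x_0,\xi_0,\eps)\,T(U,V)-\eps\,\partial_{(U,0)}\partial_{(0,V)}\nabla_\xi\hat G(x_0,\xi_0,\eps).
\]
As $\eps\to0$ this tends coefficientwise to $H\,T(U,V)$. The matrices $H$ and $P(\xi_0)$ have the same kernel, so $P(\xi_0)=LH$ for some matrix $L$. Applying $L$ to the outputs does not increase rank. This proves (a).

\subsection{Counting constants}

Now let $g(x)=Mx$. By \eqref{eq:grad}, the Jacobian matrix of $\eps^2\nabla_yF_\eps$ with respect to $(x,y)$, taken at $(x_0,Mx_0+\eps\xi_0)$, tends to the block matrix $(-HM\mid H)$.

This Jacobian is a polynomial function of the constants on the path, the $2r$ coefficients with which the $f_j$ and $f_j^2$ occur in $\eps^2F_\eps$, and the point $(x,y,\eps)$. These are at most $D=4s+d+m+1$ numbers. The polynomial function has integer coefficients and depends only on the shape of the path. The closure $\mathcal C$ of its image is therefore a semialgebraic set, defined over $\Q$, of dimension at most $D$ \cite[Chapter~2]{BCR}. It contains $(-HM\mid H)$.

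Put $k=\rank H$. Consider all $m\times d$ matrices $M'$ such that $(-H'M'\mid H')\in\mathcal C$ for some $H'$ of rank $k$. A point of $\mathcal C$ allows at most an affine space of such matrices, of dimension $(m-k)d$. They thus form a semialgebraic set over $\Q$ of dimension at most $D+(m-k)d$. If $kd>D$, this set has empty interior and lies in the zero set of a nonzero rational polynomial. It contains $M$, whose entries satisfy no such equation. Hence $kd\le D$, which proves (b) and completes the proof of Theorem~\ref{thm:main}. \qed

\section{From sketches to randomized lower bounds}

Property (S2) gives the likelihood ratio of a sketch in closed form. The usual information bounds for linear measurements follow from it.

\begin{lemma}\label{lem:info}
Let $P$ be a sketch of size $k$, let $\mathcal A$ be a Borel union of its fibers, and let $\xi$ be standard Gaussian. Let $t\ge0$ and $\sigma\ge1$, and let $i$ be uniform in $\{1,\dots,m\}$ and independent of $\xi$. Then
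\[
\bigl|\Pr[\xi\in\mathcal A]-\Pr[\xi+te_i\in\mathcal A]\bigr|\le\frac t2\sqrt{\frac km},\qquad
\bigl|\Pr[\xi\in\mathcal A]-\Pr[\sigma\xi\in\mathcal A]\bigr|\le\sqrt{\frac k2}\,\ln\sigma .
\]
\end{lemma}

\begin{proof}
Membership in $\mathcal A$ is a function of $\Sigma$. If the law of $\xi$ is multiplied by a density $\rho$, then the law of $\Sigma$ is multiplied by $\E[\rho\mid\Sigma]$. By Pinsker's inequality the probability of $\mathcal A$ changes by at most $\sqrt{\Delta/2}$, where $\Delta=-\E\ln\E[\rho\mid\Sigma]$. Write $j=\rank P(\xi)$. By (S2) we have $\E\Sigma=0$ and $\E\|\Sigma\|_2^2=\E j$.

For a shift by a fixed vector $w$, we have $\rho=\exp(\langle\xi,w\rangle-\|w\|_2^2/2)$, and (S2) gives
\[
\E[\rho\mid\Sigma]=\exp\bigl(\langle\Sigma,w\rangle-\|Pw\|_2^2/2\bigr).
\]
So $\Delta=\frac12\E\|Pw\|_2^2$. Take $w=te_i$ and average over $i$, using $\sum_i\|Pe_i\|_2^2=j\le k$ and the concavity of the square root. This is the first bound.

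For a dilation by $\sigma$, property (S2) gives $\E[\rho\mid\Sigma]=\sigma^{-j}\exp\bigl(\frac12(1-\sigma^{-2})\|\Sigma\|_2^2\bigr)$. Hence
\[
\Delta=\bigl(\ln\sigma-\tfrac12(1-\sigma^{-2})\bigr)\,\E j\le k\ln^2\sigma .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:size}
Suppose a randomized tree of cost $s$ solves $\Gap_p(g,K)$. Then $s\ge m/6$, and for some tree of cost at most $s+1$ and some admissible $x_0$, the sketch in Theorem~\ref{thm:main} has size
\[
k\ge\frac{m^{1-2/p}}{32K^2\ln(200m)} .
\]
If $p=2$ and $K=1+\delta$ with $60/\sqrt m\le\delta\le1$, there is such a sketch of size $k\ge1/(32\delta^2)$.
\end{proposition}

\begin{proof}
The input $(x,g(x),1)$ must be accepted, and adding $K$ to any one coordinate of $y$ gives an input that must be rejected. So on the first input each coordinate of $y$ is used with probability at least $1/3$. A step has at most two operands, which gives $s\ge m/6$.

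Let $\xi$ be standard Gaussian. Suppose $L>0$, and suppose $\xi'$ is a random vector with a density such that each of the events $\|\xi\|_p\le L$ and $\|\xi'\|_p\ge KL$ has probability at least $0.99$. Give every tree one more step, which computes $\tau=L\eps$ from an input $\eps$. By Fubini's theorem some $x_0$ is admissible for almost every tree. For each $\eps>0$ the algorithm accepts $(x_0,g(x_0)+\eps\xi,\eps)$ with probability at least $0.66$. With $\xi'$ in place of $\xi$, it accepts with probability at most $0.34$.

Let $\eps\to0$. By dominated convergence the same bounds hold for the probability that the limiting path accepts. Hence for at least one tree, at which $x_0$ is admissible, the union $\mathcal A$ of the accepting fibers satisfies
\[
\Pr[\xi\in\mathcal A]-\Pr[\xi'\in\mathcal A]\ge1/4 .
\]

For the first bound on $k$, take $L=m^{1/p}\sqrt{2\ln(200m)}$. A union bound over the coordinates gives $\|\xi\|_p\le L$ with probability at least $0.99$. Take $\xi'=\xi+te_i$ with $t=2KL$. Lemma~\ref{lem:info} then gives $k\ge m/(4t^2)$, as claimed.

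For the second, note that $\E(\|\xi\|_2-\sqrt m)^2\le\E(\|\xi\|_2^2-m)^2/m=2$. So $\|\xi\|_2$ is within $15$ of $\sqrt m$ with probability at least $0.99$. Take $L=\sqrt m+15$ and $\xi'=(1+\delta)^2\xi$. The assumption on $\delta$ gives $(1+\delta)(\sqrt m-15)\ge L$, so these choices are allowed. Lemma~\ref{lem:info} gives $1/4\le2\delta\sqrt{k/2}$.
\end{proof}

For a matrix product we still have to pass from an arbitrary space of measurements to a rectangular block of entries. The symmetries of matrix multiplication do this at a logarithmic loss.

\begin{lemma}\label{lem:block}
Let $P$ be a linear map of rank $k\ge1$ on the $n\times n$ matrices, and suppose $\brank(P\circ\langle n,n,n\rangle)\le R$. Then $\langle a,n,b\rangle$ has complex border rank at most $R$ for some $a,b$ with $ab\ge k/(1+\ln n)$.
\end{lemma}

\begin{proof}
Consider the $k$-dimensional complex spaces of linear forms on the output matrix whose values at $AB$ form a bilinear map of complex border rank at most $R$. Bounded complex border rank is a Zariski closed condition, so these spaces form a nonempty closed subvariety of a Grassmannian. Since $X(AB)Y=(XA)(BY)$, this subvariety is stable under $\mathrm{GL}_n\times\mathrm{GL}_n$.

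A connected solvable algebraic group acting on a nonempty complex projective variety has a fixed point \cite[Theorem~10.4]{Borel}. Apply this to the pairs of triangular matrices. A fixed space is spanned by matrix entries, because the diagonal matrices act on different entries by different characters. The triangular operations can be oriented so that with position $(i,j)$ the space contains all positions $(i',j')$ with $i'\le i$ and $j'\le j$. If row $a$ contains $b_a$ positions, the space therefore contains an $a\times b_a$ block. Finally,
\[
k=\sum_ab_a\le(1+\ln n)\max_a\,ab_a .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bounds in Corollaries~\ref{cor:mm} and~\ref{cor:mv}]
For Corollary~\ref{cor:mm} take $m=n^2$. Proposition~\ref{prop:size} gives $s\ge n^2/6$, so we may assume $\gamma>0$. Put $R=30(s+1)$. The proposition, Theorem~\ref{thm:main}(a), and Lemma~\ref{lem:block} give a product $\langle a,n,b\rangle$ of complex border rank at most $R$ with
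\[
ab=\Omega\bigl(n^{2-4/p}/(K^2\log^2n)\bigr).
\]
Its transpose $\langle b,n,a\rangle$ has the same border rank. Their tensor product is $\langle ab,n^2,ab\rangle$ and has border rank at most $R^2$. Let $J$ be the least positive integer with $Jab\ge n^{2\gamma}$. Then $J=n^{o(1)}$, and $J=O(\log^2n)$ when $p=\infty$ and $K$ is constant. Cutting into blocks shows that $\langle Jab,n^2,Jab\rangle$ has border rank at most $J^2R^2$.

Bini's theorem \cite{Bini} states that if a fixed complex tensor has border rank at most $R'$, then its $j$th tensor power has rank at most $(R')^j$ times a polynomial in $j$. Letting $j\to\infty$ with $n$ fixed gives $n^{2\omega(\gamma)}\le J^2R^2$. Hence $R\ge n^{\omega(\gamma)}/J$.

For Corollary~\ref{cor:mv} take $d=m=n$. Theorem~\ref{thm:main}(b) gives $nk\le4(s+1)+2n+1$. Together with $s\ge n/6$, this yields $s=\Omega(n+nk)$. The two bounds on $k$ in Proposition~\ref{prop:size} now give (ii), and give (i) for $\delta\ge60/\sqrt n$. Decreasing $\delta$ further only makes the problem harder.
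\end{proof}

\section{Matching algorithms}

The upper bounds combine known sketches. We give the details in order to check that their shapes match the lower bounds. Throughout, $n$ is large and $E$ denotes the residual.

\paragraph{Reduction to a large entry.} Let $E$ be an $n\times n$ matrix. For $p=\infty$ put $F=E$. For finite $p$ use exponential scaling, as in \cite{Andoni}, on the rows and the columns. That is, put $F_{ij}=E_{ij}(u_iv_j)^{-1/p}$ with independent standard exponential variables $u_i,v_j$. With $\Lambda=5(1+\ln(40n))$, each of the inequalities
\begin{equation}\label{eq:scale}
\|F\|_p\le\Lambda\|E\|_p,\qquad \|F\|_\infty\ge\|E\|_p/20
\end{equation}
holds with probability at least $0.9$.

To check this, let $p$ be finite and normalize $\|E\|_p=1$. With probability at least $0.95$, all $u_i,v_j$ are at least $1/(40n)$. The expectation of $1/u_i$ over that range is at most $1+\ln(40n)$. Markov's inequality for $\|F\|_p^p$ gives the first claim, since $p\ge2$.

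For the second, omit zero columns and put $c_j=\sum_i|E_{ij}|^p$. A minimum of independent exponential variables is exponential, with the sum of their rates. Using this first within each column and then across columns gives
\[
\|F\|_\infty^p=\frac1w\sum_j\frac{c_j}{w_j}\ge\frac1{w\sum_jc_jw_j},
\]
where $w$ and the $w_j$ are standard exponential variables, not necessarily independent. By Markov's inequality both factors in the last denominator are at most $20$ with probability at least $0.9$. This proves \eqref{eq:scale}.

\paragraph{Matrix products.} Assume $K\ge\ln^2n$, so that $K\ge160\Lambda$, and put $b=\lceil160\Lambda n^{1-2/p}/K\rceil$. Give each row and each column of $F$ an independent random sign and an independent random label in $\{1,\dots,b\}$. Add the signed rows with equal labels, and then the signed columns with equal labels. These operations and the scaling can be applied to the rows of $A$, the columns of $B$, and both sides of $C$. So the resulting $b\times b$ matrix costs $O(n^2)$ steps and one product $\langle b,n,b\rangle$.

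Let $Z_{ij}$ be the entry of this matrix to which $F_{ij}$ contributes. H\"older's inequality, applied to row $i$, column $j$, and the whole matrix, gives
\[
\E Z_{ij}^2\le F_{ij}^2+\frac{\|F_{i\cdot}\|_2^2+\|F_{\cdot j}\|_2^2}{b}+\frac{\|F\|_2^2}{b^2}
\le\|F\|_p^2\Bigl(1+\frac{n^{1-2/p}}b\Bigr)^2 .
\]
Set $\theta=K\tau/20$. If $\|F\|_p\le\Lambda\tau$, then each event $|Z_{ij}|\ge\theta$ has probability at most $1/16$.

In the other direction, let $\sigma,\sigma'$ be the signs of row $i$ and column $j$. Averaging $\sigma\sigma'Z_{ij}$ over their four values gives $F_{ij}$. So if $|F_{ij}|\ge\theta$, the event $|Z_{ij}|\ge\theta$ has probability at least $1/4$.

Keep $F$ fixed and repeat the choice of signs and labels $O(\log n)$ times. Reject if, for some $(i,j)$, this event occurs in at least one eighth of the trials. By \eqref{eq:scale}, a Chernoff bound, and a union bound over the entries, the answer is right with probability at least $0.8$. Since $b\le n^{\gamma+o(1)}$, the usual recursive algorithms \cite[Chapter~15]{BCS} give total cost $n^{\eta+o(1)}$. This completes the proof of Corollary~\ref{cor:mm}.

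The rectangular bound of Uzna\'nski \cite{Uzn}, in the form of \cite[Theorem~1.2]{ABZ}, gives $\omega(\gamma)\le(1+\gamma/2)^2$. So $n^{2+o(1)}$ steps suffice when $2/p+\kappa\ge3-2\sqrt2$. For instance, they suffice to estimate the largest error within a factor $n^{0.172}$.

\paragraph{A fixed matrix.} For Corollary~\ref{cor:mv}(ii), apply the same procedure to the vector $E=y-Mx$, with row operations only. The proof of \eqref{eq:scale} applies without the column variables. The row operations form a $b\times n$ matrix $S$, and the entries of $SM$ are constants of the tree, so a trial costs $O(nb)$ steps. The second moment is now at most $\|F\|_p^2(1+n^{1-2/p}/b)$. It therefore suffices to take $b=\lceil(160\Lambda/K)^2n^{1-2/p}\rceil$.

For (i), use the estimator of \cite{AMS}. The average of $(r^\T y-(r^\T M)x)^2$ over $k$ random sign vectors $r$ has mean $\|E\|_2^2$ and variance at most $2\|E\|_2^4/k$. Chebyshev's inequality shows that $k=O(\delta^{-2})$ suffices, at cost $O(nk)$. Computing $E$ directly costs $O(n^2)$. This completes the proof of Corollary~\ref{cor:mv}.

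\section{Prior work and scope}

The starting point is Chen's theorem \cite{Chen} that deterministic exact verification of a bilinear map bounds its border rank. Randomized trees were studied by B\"urgisser, Karpinski, and Lickteig \cite{BKL}. B\"urgisser \cite{Bur} bounded the approximative complexity of a single polynomial by the randomized cost of testing its graph, and he credits the method also to unpublished work of Lickteig. With many outputs, Freivalds' test rules out the corresponding bound by a constant factor, and Theorem~\ref{thm:main} identifies the part of the map that a tree must pay for. Leading terms at infinitesimal points were used against randomized trees in \cite{GKMS}. Andrews \cite{Andrews} combined degenerations with the Baur--Strassen theorem to relate identity testing to border rank. Counting constants is the classical method of Motzkin and Belaga \cite[Chapter~5]{BCS}.

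Ranks of Hessians give lower bounds in real communication complexity \cite{Gri,BDHLM}. That a polynomial gradient has affine fibers is classical. The constant Jacobian in Lemma~\ref{lem:fibers} is a version of the corresponding property of the quasi-translations of Gordan and Noether \cite{GN,dB}. The fixed point argument in Lemma~\ref{lem:block} is standard in the study of border rank \cite{LM}. What is new here is the use of these fibers to turn a whole tree into a sketch, with the cost bounds (a) and (b).

Li, Nguyen, and Woodruff \cite{LNW} showed that turnstile streaming algorithms can be replaced by linear sketches. Their result concerns memory, whereas our trees may store the whole input. A Gaussian vector with one large entry is the hard distribution in \cite{ANPW}, and adaptive measurements of such vectors are analyzed in \cite{PW}. Hashing a product through its factors is due to Pagh \cite{Pagh}.

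Our lower bounds count exact real operations and use arbitrarily small residuals. They say nothing about bit complexity, and they do not settle Chen's question about fixed positive characteristic. Corollary~\ref{cor:mv} gives polynomial lower bounds outright. Corollary~\ref{cor:mm} is an equality of exponents, and it gives a superquadratic exponent only if $\omega>2$. Chen reports a preprint stating $\omega=9/4$. We have not examined it, and none of our proofs uses it. With that value, estimating the largest entry of $C-AB$ within a constant factor requires $\Omega(n^{9/4}/\log^2n)$ randomized steps.

\begin{thebibliography}{99}\small

\bibitem{AMS} N. Alon, Y. Matias, and M. Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. System Sci.} 58 (1999).

\bibitem{ABZ} A. Amanov, M. van den Berg, and J. Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054, 2026.

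\bibitem{Andoni} A. Andoni. High frequency moments via max-stability. \emph{ICASSP}, 2017.

\bibitem{ANPW} A. Andoni, H. L. Nguyen, Y. Polyanskiy, and Y. Wu. Tight lower bound for linear sketches of moments. \emph{ICALP}, 2013.

\bibitem{Andrews} R. Andrews. On matrix multiplication and polynomial identity testing. \emph{FOCS}, 2022.

\bibitem{BS} W. Baur and V. Strassen. The complexity of partial derivatives. \emph{Theoret. Comput. Sci.} 22 (1983).

\bibitem{Bini} D. Bini. Relations between exact and approximate bilinear algorithms. Applications. \emph{Calcolo} 17 (1980).

\bibitem{BDHLM} M. Blanc, P. Dwivedi, M. R. D. Hansen, N. Limaye, and M. Mahajan. Tight lower bounds for algebraic communication and applications. arXiv:2609.17082, 2026.

\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{dB} M. de Bondt. Quasi-translations and singular Hessians. arXiv:1501.05168, 2015.

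\bibitem{Borel} A. Borel. \emph{Linear Algebraic Groups}, second edition. Springer, 1991.

\bibitem{Bur} P. B\"urgisser. The complexity of factors of multivariate polynomials. \emph{Found. Comput. Math.} 4 (2004). Corrected version: arXiv:1812.06828.

\bibitem{BCS} P. B\"urgisser, M. Clausen, and M. A. Shokrollahi. \emph{Algebraic Complexity Theory}. Springer, 1997.

\bibitem{BKL} P. B\"urgisser, M. Karpinski, and T. Lickteig. On randomized semi-algebraic test complexity. \emph{J. Complexity} 9 (1993).

\bibitem{Chen} Chen Xiangle. Deterministic verification and computation of real matrix products have the same arithmetic exponent. arXiv:2611.34814, 2026.

\bibitem{Freivalds} R. Freivalds. Fast probabilistic algorithms. \emph{MFCS}, 1979.

\bibitem{GN} P. Gordan and M. Noether. Ueber die algebraischen Formen, deren Hesse'sche Determinante identisch verschwindet. \emph{Math. Ann.} 10 (1876).

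\bibitem{Gri} D. Grigoriev. Probabilistic communication complexity over the reals. \emph{Comput. Complexity} 17 (2008).

\bibitem{GKMS} D. Grigoriev, M. Karpinski, F. Meyer auf der Heide, and R. Smolensky. A lower bound for randomized algebraic decision trees. \emph{STOC}, 1996.

\bibitem{LM} J. M. Landsberg and M. Micha{\l}ek. On the geometry of border rank decompositions for matrix multiplication and other tensors with symmetry. \emph{SIAM J. Appl. Algebra Geom.} 1 (2017).

\bibitem{LNW} Y. Li, H. L. Nguyen, and D. P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. \emph{STOC}, 2014.

\bibitem{Pagh} R. Pagh. Compressed matrix multiplication. \emph{ACM Trans. Comput. Theory} 5 (2013).

\bibitem{PW} E. Price and D. P. Woodruff. Lower bounds for adaptive sparse recovery. \emph{SODA}, 2013.

\bibitem{Uzn} P. Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

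\end{thebibliography}

\end{document}
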